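\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\kk}{\mathbf k}
\newcommand{\N}{\operatorname{N}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
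\newcommand{\End}{\operatorname{End}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\card}{\operatorname{Card}}

\title{Effective equidistribution of divergent and periodic\\
torus orbits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group with simply connected derived group
over an arbitrary global function field. We prove an effective
equidistribution theorem for adelic orbits of tori of $G$. The tori
satisfy a generation hypothesis, but they may be split or not, maximal
or not, and no splitting condition is imposed at any fixed place. The
error is controlled by the least height of an intermediate subalgebra.
For split maximal tori, we obtain the equidistribution of single packets
of divergent orbits of arbitrary type. For anisotropic maximal tori
without intermediate subalgebras, we obtain Duke's theorem in every
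rank, with error $D^{-c/\log\log D}$ in the discriminant $D$.
\end{abstract}

\section{Introduction}

Duke's theorem \cite{Duk} says that the closed geodesics of a given
discriminant on the modular surface equidistribute as the discriminant
grows. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}
placed it in a general problem: adelic torus orbits should
equidistribute unless they are trapped by an intermediate subgroup of
small complexity. They settled the case of totally real cubic fields.
Entropy bounds in all degrees are given in \cite{Kha}, and the recent
preprints \cite{OAI} treat totally real fields of prime degree, as well
as primitive quartic and sextic ones. For function fields, see
\cite{ST,Sae} on forms of $\PGL_2$. For non-maximal tori in
$\PGL_2\times\PGL_2$, see \cite{ST,Saw} when the constant field is
large, and \cite{BBK} over $\mathbb Q$ under the Riemann hypothesis.

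When the torus is split, the problem is about divergent orbits. See
\cite{EMS,SZ} for translates of a fixed real orbit, and
\cite{DS1,DS2} for packets of one particular type. Dang, Paulin and
Sayous \cite{DPS} treat this type for $\GL_n$ over a function field
whose affine ring is principal. They leave open the removal of this
assumption, the adelic version and the question of an error term. Our
purpose is to treat the general problem over function fields, with an
error term, by one argument for divergent and periodic orbits.

Throughout, $K$ is a global function field with field of constants
$\F_q$, algebraic closure $\overline K$ and ring of ad\`eles $\A$, and
$\widehat\OO=\prod_v\OO_v$. We fix a split connected reductive group
$G\subset\GL_n$ over $\F_q$, with Lie algebra $\g$, whose derived group
$G'$ is nontrivial and simply connected. A superscript $1$ on an adelic
group denotes the subgroup on which all $K$-rational characters have
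absolute value $1$. Let
\[
X=G(\A)^1/G(K)\,,
\]
with its invariant probability measure $m_X$. Let $\K=G(\widehat\OO)$.
For an effective divisor $\n$, of norm $\N(\n)=q^{\deg\n}$, let
$\K(\n)$ be the principal congruence subgroup. A function on $X$ has
\emph{level} $\n$ if it is $\K(\n)$-invariant.

We also fix a split $\F_q$-torus $T_0\subset G$ which is
\emph{admissible}, in the following sense.
\begin{itemize}
\item[(A1)] Every cocharacter of $G/G'$ lifts to $T_0$.
\item[(A2)] The conjugates of $\Lie T_0$ span $\g$ over $\overline K$.
\end{itemize}
A maximal torus is admissible as soon as
\begin{equation}\label{eq:roots}
\text{no root of $G$ has zero differential.}
\end{equation}
Condition \eqref{eq:roots} holds for $\GL_n$ and
$\operatorname{GSp}_{2n}$ in every characteristic. It can fail only
if $q$ is even and $G'$ has a factor $\operatorname{Sp}_{2n}$ with
$n\geq1$. See Remark \ref{rem:two} for what may then happen.

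Let $T\subset G$ be any $K$-torus conjugate to $T_0$ over
$\overline K$, with Lie algebra $\ttt$, and let $g\in G(\A)^1$. The
compact set
\[
Y=g\,T(\A)^1\,G(K)\subset X
\]
carries a homogeneous probability measure $\mu_Y$. For a bounded
function $f$ on $X$, let $f^+$ be its average along the
$G'(\A)$-orbits, and let $m_Y(f)=\mu_Y(f^+)$. We have $m_Y=m_X$ if $G$
is semisimple or if $T$ is split.

We write $H_g(V)$ for the height, or normalized covolume, of a
$K$-subspace $V$ of a representation of $G$, relative to $g$ (see
Subsection \ref{sub:heights}). Let $\mathcal E$ be the \'etale
$K$-algebra of $n\times n$ matrices spanned by $T(K)$. An
\emph{intermediate subalgebra} is a subalgebra
$\m=\Lie(M)\cap\g(K)$, where $M$ is a proper smooth connected subgroup
of $G_{\overline K}$ containing $T$. We define
\[
D=H_g(\mathcal E)^2,\qquad \ell=2+\log_qD,\qquad
\Delta=\min_{\m\ \text{intermediate}}H_g(\m)\,.
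\]
The number $D$ is the discriminant of the order of $\mathcal E$
attached to $g$. We say that $Y$ is \emph{semistable} if $H_g(V)\geq1$
for every $T$-stable subspace $V$ of $K^n$. This is necessary for $Y$ to
meet the open set $\K\,G(K)$.

\begin{theo}\label{theo:main}
There exist $c,C>0$, depending only on $K$, $G\subset\GL_n$ and $T_0$,
such that if $Y$ is semistable and $f:X\to[-1,1]$ has level $\n$, then
\[
|\mu_Y(f)-m_Y(f)|\leq C\,(\ell\,\N(\n))^{C}\;\Delta^{-c/\log\ell}\,.
\]
\end{theo}

Our first application is to divergent orbits. Let $T=T_0$ be maximal,
let $\mathbb L$ be the cocharacter lattice of $T\cap G'$, and let
$\varpi$ be an id\`ele with $|\varpi|=q$. The divergent adelic orbit
$g\,(T(\A)\cap G(\A)^1)\,G(K)$ is the union of the \emph{slices}
$Y_\kk=g\,\kk(\varpi)\,T(\A)^1G(K)$ for $\kk\in\mathbb L$. Its
homogeneous measure is the infinite measure
$\overline\mu_g=\sum_\kk\mu_{Y_\kk}$.

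For a Borel subgroup $B=TU$, write $g\in\K\,t\,U(\A)$ with $t\in T(\A)$,
and define $h_B\in\mathbb L\otimes\mathbb R$ by
$\langle\chi,h_B\rangle=\log_q|\chi(t)|$ for all characters $\chi$. The
convex hull $\Pi_g$ of the points $-h_B$ is, up to sign, Arthur's
polytope \cite{Art}. It plays the role of the compact core of
\cite{DPS}. Let $w(g)$ be the minimum of $\log_qH_g(\m)$ over the
intermediate subalgebras on which $T$ acts with determinant $1$.

\begin{theo}\label{theo:div}
Assume \eqref{eq:roots}. For every locally constant function $f$ on $X$
with compact support, there exists $C_f>0$ such that, whenever
$w(g)\geq C_f(\log\ell)^2$,
\[
\Big|\,\frac{\overline\mu_g(f)}{\card(\Pi_g\cap\mathbb L)}-m_X(f)\,\Big|
\leq C_f\,\frac{(\log\ell)^2}{w(g)}\,.
\]
\end{theo}

The family with denominator $s$ in \cite[Theorem 1.2]{DPS} is the image
of one such adelic orbit, with $w(g)$ and $\ell$ both comparable to
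$\log|s|$ (see Remark \ref{rem:gln}). Theorem \ref{theo:div} applies to
packets of any type, to other groups, and to any $K$.

Our second application is to periodic orbits.

\begin{theo}\label{theo:per}
Assume \eqref{eq:roots}. Let $T$ be a maximal torus which is anisotropic
modulo the centre of $G$. Then $Y$ is semistable for every $g$. If
$\ttt$ is the only intermediate subalgebra, then for every
$f:X\to[-1,1]$ of level $\n$,
\[
|\mu_Y(f)-m_Y(f)|\leq C\,\N(\n)^C\,D^{-c/\log\ell}\,,
\]
where $c,C>0$ depend only on $K$ and $G\subset\GL_n$.
\end{theo}

The hypotheses on $T$ hold when the Galois group is transitive on the
roots. For $\GL_n$, they hold when $\mathcal E/K$ is a separable field
extension of degree $n$ without intermediate field. The order and the
local types of the lattices are arbitrary.

These results have three limitations. The saving is not a fixed power
of $\Delta$. Theorem \ref{theo:main} gives nothing unless $\log\Delta$
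is larger than a multiple of $(\log\log D)^2$, so it does not cover
sequences along which $\Delta$ grows extremely slowly compared with
$D$. Finally, $G$ is assumed to be split.

\medskip
The proof does not use entropy or any classification of measures. In
Section \ref{sec:steps}, we move along $Y$ by random steps supported on
split places of polynomial size in $\ell$. By the Riemann hypothesis for
curves, these steps have a spectral gap, as in \cite{JMV}. In Section
\ref{sec:mass}, a height function in the style of \cite{EMM} prevents
the escape of mass. In Section \ref{sec:closing}, we prove a closing
lemma: if many points of $Y$ in one $\K$-orbit have their tangent spaces
in a common proper subspace, then $\Delta$ is small.

The main step is Section \ref{sec:inv}. We average a test function over
the $2^k$ subproducts of $k$ random steps. The average has variance
exponentially small in $k$, while its level has norm only
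$\ell^{O(k)}$. Hence many generic points of $Y$ agree at this level, and
their relative positions at one further place almost preserve $\mu_Y$.
Strong approximation concludes in Section \ref{sec:end}, and Section
\ref{sec:appl} contains the two applications.

The use of nearby generic points together with a closing lemma comes
from \cite{EMV,EMMV}, where the acting group is semisimple. Getting
invariance from commuting actions at different places goes back to
Rudolph and Host \cite{Rud,Hos}. The use of returns under many primes in
place of an entropy hypothesis is inspired by \cite{BL,Lin}.

\section{Background material}

The letters $c,C$ denote positive constants depending only on
$K,G,T_0$, whose values may change from one occurrence to the next.
Implied constants have the same dependence. Let $d=\dim G$ and
$r=\dim T_0$. All divisors are effective.

\subsection{Heights}\label{sub:heights}

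The only representations $W$ of $G$ whose heights we use are the
exterior powers of the standard one, and of the conjugation actions on
$n\times n$ matrices, on $\g$ and on $\End\g$. At every place we use the
maximum norm in an $\F_q$-basis. For $x\in G(\A)$ and a nonzero vector
$w$ defined over a finite extension $K'$, let
\[
H_x(w)=\prod_u\|xw\|_u^{1/[K':K]}\,,
\]
the product being over the normalized absolute values of $K'$. The
height of a subspace is the height of a Pl\"ucker vector. For
$y\in G(\A)$, let $\|y\|=\prod_v\|y\|_v$, where $\|y\|_v$ is the largest
absolute value of an entry of $y_v$ or $y_v^{-1}$. For $\kappa\in\K$ and
$\gamma\in G(K)$, we have
\begin{equation}\label{eq:height}
H_{\kappa x\gamma}(w)=H_x(\gamma w),\qquad H_1(w)\geq1,\qquad
\|y\|^{-C}\leq \frac{H_{yx}(w)}{H_x(w)}\leq\|y\|^C\,.
\end{equation}
Heights of subspaces satisfy the standard inequality
\begin{equation}\label{eq:submod}
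H_x(V\cap V')\,H_x(V+V')\leq H_x(V)\,H_x(V')\,.
\end{equation}
By counting lattices, for $R\geq2$ there are at most $R^C$ cosets
$\K x$ with $\|x\|\leq R$. Hence there are at most $R^C$ elements
$\gamma\in G(K)$ with $\|\gamma\|\leq R$. Also
$[\K:\K(\n)]\leq\N(\n)^C$.

\begin{lemm}\label{lem:constr}
(1) Let $\Phi$ be a fixed map between subsets of projective spaces over
$\overline K$, whose graph is constructible and defined over $\F_q$.
There are a finite extension $K'/K$ and $C>0$ such that, for every
$K$-point $\beta$ of its domain, $\Phi(\beta)$ is defined over $K'$ and
$H_1(\Phi(\beta))\leq H_1(\beta)^C$.

(2) Let $\mathcal B$ be a $K$-subspace of $\End\g$, and let $M$ be the
reduced identity component of its stabilizer in $G_{\overline K}$. Then
$H_1(\Lie(M)\cap\g(K))\leq C\,H_1(\mathcal B)^C$.
\end{lemm}

\begin{proof}
(1) On each piece of a finite partition, the composite of $\Phi$ with a
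fixed power of Frobenius is given by homogeneous polynomials over
$\F_q$, see \cite[\S3.2]{Mar}. Both claims follow.

(2) The map $\mathcal B\mapsto\Lie M$ has a constructible graph.
Indeed, over the generic point of an irreducible subvariety of a
Grassmannian, the reduced stabilizer becomes smooth after a finite
purely inseparable extension. It spreads out to a smooth group scheme
over a purely inseparable cover of a dense open subset, and we conclude
by noetherian induction.

By (1), $\Lie M$ is cut out by boundedly many linear equations whose
coefficients lie in a fixed $K'$ and have height at most
$H_1(\mathcal B)^C$. Expand them in a fixed $K$-basis of $K'$. This
basis is an integral basis at almost every place, so the coordinates
have height at most $C\,H_1(\mathcal B)^C$. Cramer's rule concludes.
\end{proof}

\subsection{Systoles and strong approximation}

For $x\in X$, let $\sys(x)=\min_{w\in K^n\smallsetminus\{0\}}H_x(w)$,
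computed with any representative, and let
$X^{<\epsilon}=\{\sys<\epsilon\}$. By (A1), we have $G=S\ltimes G'$ for
a subtorus $S$ of $T_0$. Fix a relatively compact Borel fundamental
domain $\mathcal Z$ for $S(K)$ in $S(\A)^1$. Every $x\in X$ can be
written $\zeta y\,G(K)$ with $y\in G'(\A)$ and a unique
$\zeta\in\mathcal Z$, which labels the $G'(\A)$-orbit of $x$. We use two
standard consequences of the existence of Siegel sets for $G'$
\cite{Har}. For $R\geq2$,
\begin{equation}\label{eq:reduc}
m_X(X^{<1/R})\leq CR^{-c},\quad\text{and one may take }\|y\|\leq R^C
\text{ if }\sys(x)\geq1/R\,.
\end{equation}

Let $U_\alpha(\xi)$ be the root elements of $G'$, for a split maximal
torus over $\F_q$. With the usual normalization,
\begin{equation}\label{eq:coroot}
\alpha^\vee(\xi)=n_\alpha(\xi)\,n_\alpha(1)^{-1}\quad\text{where}\quad
n_\alpha(\xi)=U_\alpha(\xi)\,U_{-\alpha}(-\xi^{-1})\,U_\alpha(\xi)\,.
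\end{equation}
Since $G'$ is simply connected and $\OO_v$ is local, every element of
$G'(\OO_v)$ is a product of boundedly many integral root elements.

\begin{lemm}\label{lem:approx}
Let $v$ be a place outside $\n$, let $\zeta\in\mathcal Z$ and
$y\in G'(\A)$. There exists $y'\in G'(K_v)$ with
$\zeta y\,G(K)\in\K(\n)\,y'\zeta\,G(K)$ and
$\|y'\|\leq(\|y\|\N(\n+v))^C$.
\end{lemm}

\begin{proof}
By the Cartan decomposition and \eqref{eq:coroot}, we have
$y=\prod_jU_{\alpha_j}(\xi_j)$ for a fixed finite sequence of roots,
with $\xi_j\in\A$ and $|\xi_j|_{v'}\leq\|y\|_{v'}^C$ at all places $v'$.
Let $A$ be a large constant. By the Riemann--Roch theorem, there are
$\theta_j\in K$ with
\[
|\theta_j-\xi_j|_{v'}\leq|\n|_{v'}(\|y\|_{v'}\|\zeta\|_{v'})^{-A}
\ \ (v'\neq v),\qquad |\theta_j|_v\leq(\|y\|\N(\n+v))^C\,.
\]
Let $\gamma=\prod_jU_{\alpha_j}(\theta_j)$. Away from $v$, the element
$\zeta y\gamma^{-1}\zeta^{-1}$ lies in $\K(\n)$. We take for $y'$ its
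component at $v$.
\end{proof}

\subsection{Homogeneous measures on torus orbits}

Let $L$ be the splitting field of $T$. It is Galois over $K$, of degree
dividing $n!$. We transport a fixed basis of cocharacters of $T_0$ to a
basis $\lambda_1,\dots,\lambda_r$ for $T$, defined over $L$. The
derivatives $E_i=d\lambda_i(1)$ form a basis of $\ttt\otimes L$. We have
$\mathcal E\otimes L=\bigoplus_\chi Le_\chi$, where the $e_\chi$ are the
projectors on the weight spaces of $T$ in $L^n$. The integer
$b=2\max_{\chi,i}|\langle\chi,\lambda_i\rangle|$ depends only on $T_0$.

For every $v$, the elements $a\in\mathcal E\otimes K_v$ such that
$g_vag_v^{-1}$ is integral form an order. Let $\dd$ be the divisor
defined by the discriminants of these orders, for the trace form of
$\mathcal E/K$. The product formula gives $\N(\dd)=D$. The field $L$ is
the compositum of the conjugates of the factors of $\mathcal E$, and the
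different of a compositum divides the product of the differents. Hence
the genus of $L$ is $O(\ell)$.

Each $e_\chi$ pairs integrally with these orders under the trace form.
So the entries of $ge_\chi g^{-1}$ have absolute value at most
$|\dd|_u^{-1}$ at every place $u$ of $L$. The same holds for
$gE_ig^{-1}$, whence
\begin{equation}\label{eq:DeltaD}
\Delta\leq H_g(\ttt)\leq D^r\,.
\end{equation}
The matrix in $W$ of $gtg^{-1}=\sum\chi(t)\,ge_\chi g^{-1}$ is a
polynomial over $\F_q$ in the entries of $gt^{\pm1}g^{-1}$. By
identifying coefficients of characters, for every weight component $w'$
of a vector $w\in W(K)$ and every $x\in gT(\A)$, we obtain
\begin{equation}\label{eq:proj}
\|xw'\|_u\leq|\dd|_u^{-C}\,\|xw\|_u\,.
\end{equation}

Let $\Omega=(\A_L^1/L^\times)^r$, with its Haar probability measure. For
$z\in(\A_L^1)^r$, let
\[
\tau(z)=N_{L/K}\Big(\prod_i\lambda_i(z_i)\Big)\in T(\A)^1,\qquad
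x(z)=g\,\tau(z),\qquad a(z)=g\,\tau(z)\,g^{-1},
\]
so that $x(zs)=a(s)\,x(z)$. We identify $\Omega$ with a Borel set of
representatives when needed. Let $\mu$ be the law of $x(z)G(K)$ for
$z\in\Omega$. It is invariant under every $a(s)$.

The measure $\mu_Y$ is the average of the measures $\mu$ attached to
$gt$ for $t\in T(\A)^1$. Replacing $g$ by $gt$ does not change the
height of any $T$-stable $K$-subspace. \emph{It therefore suffices to
bound $|\mu(f)-\mu(f^+)|$.}

If the $z_i$ are units congruent to $1$ modulo $\dd+\n$, then
$a(z)=1+\sum(\chi(\tau(z))-1)\,ge_\chi g^{-1}$ belongs to $\K(\n)$. So a
function of level $\n$ pulls back to a combination of characters of
$\Omega$ whose conductors divide $\dd+\n$.

\section{Random steps along the torus}\label{sec:steps}

A \emph{scale} is a power $Q$ of $q^{n!}$ with $Q\geq C_0\,\ell^{16}$,
where $C_0$ is a sufficiently large constant. Let $\n$ be a divisor with
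$\deg\n\leq Q^{1/8}$. Let $\PP=\PP(Q,\n)$ be the set of places $u$ of
$L$ of norm $Q$ lying over totally split places of $K$ outside
$\dd+\n$. We fix uniformizers $\varpi_u$, seen as id\`eles. A
\emph{random step} is
\[
s=(\varpi_{u_1}\varpi_{u_1'}^{-1},\dots,\varpi_{u_r}\varpi_{u_r'}^{-1})
\in(\A_L^1)^r\,,
\]
where the $2r$ places are independent and uniform in $\PP$. We have
$\|a(s)\|\leq Q^C$.

We call $s$ \emph{separated} if these $2r$ places lie over distinct
places of $K$. If $u\in\PP$ lies over $v$, then $L_u=K_v$ and
$g\lambda_ig^{-1}$ is a cocharacter of $G$ defined over $\OO_v$. For
separated $s$, the components of $a(s)$ below $u_i$ and $u'_i$ are
$g\lambda_i(\varpi_{u_i})g^{-1}$ and
$g\lambda_i(\varpi_{u'_i})^{-1}g^{-1}$, and its other components are
trivial.

\begin{lemm}\label{lem:gap}
(1) We have $\card\PP\geq Q^{15/16}$. In particular, $s$ is separated
with probability at least $1-Q^{-1/4}$.

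(2) Let $\psi$ be a character of $\Omega$ with conductor dividing
$\dd+\mathfrak f$, where $\deg\mathfrak f\leq2Q^{1/8}$ and $\mathfrak f$
is prime to the places in $\PP$. Then $\E\,\psi(s)\geq0$, and
$\E\,\psi(s)\leq1/3$ if $\psi\neq1$.
\end{lemm}

\begin{proof}
We use Weil's Riemann hypothesis in the following form
\cite[Chap.~5 and 9]{Ros}. Let $L$ have genus $g_L$ and $q_L$ constants,
and let $Q=q_L^{\,j}$. The number of places of norm $Q$ is
$Q/j+O((g_L+1)\sqrt Q)$. Moreover, let $\chi$ be a unitary id\`ele class
character which is nontrivial on $\A_L^1$, with conductor of degree $e$.
Then the sum of $\chi(\varpi_u)$ over its unramified places of norm $Q$
is $O((g_L+e+1)\sqrt Q)$.

Our $Q$ is a power of $q_L$. Only $O(\sqrt Q)$ places of norm $Q$ are
missing from $\PP$, since a place with residue degree greater than $1$
over $K$ lies over a place of norm at most $\sqrt Q$. This gives (1).

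For (2), extend the components of $\psi$ to unitary id\`ele class
characters $\psi_i$. Then
$\E\,\psi(s)=\prod_i|\E_{u\in\PP}\,\psi_i(\varpi_u)|^2$. For a
nontrivial component, the average is $O(Q^{5/8-15/16})$.
\end{proof}

\begin{lemm}\label{lem:growth}
Let $x\in gT(\A)^1$. Let $w\in W(K)$ have nonzero components $w',w''$ of
distinct weights, with
$H_x(w)\leq q^{\sqrt Q}\min\{H_x(w'),H_x(w'')\}$. Then, with probability
at least $1-Q^{-1/4}$, we have $H_{a(s)x}(w)\geq Q\,H_x(w)$.
\end{lemm}

\begin{proof}
By \eqref{eq:proj}, the ratios $\|xw'\|_u/\|xw\|_u$ are at most $1$
outside $\dd$, and their product over the places dividing $\dd$ is at
most $q^{C\ell}$. Their total product is at least $q^{-C\sqrt Q}$. Hence
they equal $1$ at all but $O(\sqrt Q)$ places of $\PP$, and similarly
for $w''$. With probability at least $1-Q^{-1/4}$, the step is separated
and avoids these exceptional places.

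Let $\chi',\chi''$ be the two weights. By \eqref{eq:proj} again, the
norm of $xw$ is then multiplied by at least
$Q^{-\min\{\langle\chi',\lambda_i\rangle,\langle\chi'',\lambda_i\rangle\}}$
below $u_i$, and by at least
$Q^{\max\{\langle\chi',\lambda_i\rangle,\langle\chi'',\lambda_i\rangle\}}$
below $u_i'$. The product of all these factors is
$Q^{\sum_i|\langle\chi'-\chi'',\lambda_i\rangle|}\geq Q$.
\end{proof}

\section{Non-escape of mass}\label{sec:mass}

\begin{prop}\label{prop:mass}
If $Y$ is semistable, then $\mu(X^{<1/R})\leq\ell^{\,C}R^{-c}$ for all
$R\geq1$.
\end{prop}

\begin{proof}
Let $Q$ be the least scale, and use the steps from $\PP(Q,0)$. Let
$x\in gT(\A)^1$. Among the $T$-stable subspaces of $L^n$ of least
height, there is a largest one, by \eqref{eq:submod}. It is Galois
invariant, hence defined over $K$. So every $T$-stable subspace of $L^n$
has height at least $1$.

Suppose that $V\subset K^n$ has $H_x(V)<1$. Then $V$ is not $T$-stable,
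so the weight polytope of its Pl\"ucker vector has at least two
vertices. The components at the vertices are Pl\"ucker vectors of
$T$-stable subspaces, being limits of $V$ under cocharacters. Thus Lemma
\ref{lem:growth} applies to $V$.

Choose a constant $A\geq1$ such that a step changes the logarithm of the
height of any subspace by at most $\beta=A\log Q$. Define
\[
\delta_x(V)=-\log H_x(V)-3\beta\dim V\,(n-\dim V),\qquad
\delta(x)=\max_{V\subset K^n}\delta_x(V)\geq0\,.
\]
By \eqref{eq:submod}, if neither of $V,V'$ contains the other, then
\[
\delta_x(V\cap V')+\delta_x(V+V')\geq\delta_x(V)+\delta_x(V')+6\beta\,.
\]
Hence the subspaces with $\delta_x(V)\geq\delta(x)-2\beta$ form a chain.
If $\delta(x)>2\beta$, they all have height less than $1$. In that case,
with probability at least $1-(n+1)Q^{-1/4}$, a step decreases each of
their values by at least $\log Q$. The values of the other subspaces
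remain below $\delta(x)-\beta$, so that
$\delta(a(s)x)\leq\delta(x)-\log Q$.

Let $\rho=e^{\delta/(8A)}$, a continuous function on $X$. Treating
separately the case $\delta(x)\leq2\beta$, we get on $Y$
\[
\E\,\rho(a(s)x)\leq\big(Q^{-1/(8A)}+(n+1)Q^{-1/8}\big)\rho(x)+Q^{3/8}
\leq\tfrac12\rho(x)+Q^{3/8}\,.
\]
The measure $\mu$ is invariant and compactly supported, so
$\mu(\rho)\leq2Q^{3/8}$. On $X^{<1/R}$ we have
$\delta\geq\log R-3n\beta$. Markov's inequality and $Q\leq\ell^{\,C}$
conclude.
\end{proof}

\section{A closing lemma}\label{sec:closing}

For $x_0\in G(\A)^1$ and a $K$-subspace $\m$ of $\g$, let $Z(x_0,\m)$ be
the set of $z\in\Omega$ for which there exists $\gamma\in G(K)$ with
\begin{equation}\label{eq:Z}
x(z)\,\gamma\in\K x_0\quad\text{and}\quad\Ad(\gamma^{-1})\,\ttt\subset\m\,.
\end{equation}
This does not depend on the representative of $z$, and the indicator
function of this set has conductor dividing $\dd$.

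We will use twice that $T$ has nontrivial image in every simple adjoint
quotient of $G$. Otherwise $T$ would lie in a proper smooth normal
subgroup, against (A2).

\begin{prop}\label{prop:closing}
Let $R\geq\ell$, $\|x_0\|\leq R$ and $\m\neq\g$. If
$\Prob(Z(x_0,\m))\geq1/R$, then $\Delta\leq R^C$.
\end{prop}

\begin{proof}
We argue by induction on $\dim\m$, the set $Z(x_0,0)$ being empty. Let
$Q$ be the least scale with $Q\geq(2R)^{16}$, so that $Q\leq R^C$. We
use the steps from $\PP(Q,0)$ and write $Z=Z(x_0,\m)$.

\smallskip\noindent\emph{Step 1: many returns preserve $\m$.}
For independent $z$ and $s$, Lemma \ref{lem:gap} (2) gives
\[
\Prob(z\in Z,\ zs\in Z)=\sum_\psi|\widehat{1_Z}(\psi)|^2\,\E\,\psi(s)
\geq R^{-2}\,.
\]
For such a pair, choose $\gamma$ as in \eqref{eq:Z} for $z$, depending
only on $z$, and $\gamma'$ for $zs$. Let $\eta=\gamma^{-1}\gamma'$. Then
\begin{equation}\label{eq:loop}
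x_0\,\eta\,x_0^{-1}\in\K\,a(s)^{-1}\K\,.
\end{equation}
Hence $\|\eta\|\leq Q^{A}$ for a constant $A$, and $\eta$ takes at most
$Q^C$ values. Moreover $z\in Z(x_0,\m\cap\Ad(\eta)\m)$.

Suppose that the pairs with $\Ad(\eta)\m\neq\m$ have probability at
least $R^{-2}/2$. Then $\Prob(Z(x_0,\m'))\geq R^{-C}$ for some
$\m'\subsetneq\m$, and the induction hypothesis concludes. Otherwise, we
may fix $z$, $\gamma$ and a set $\mathcal S$ of steps, of probability at
least $R^{-2}/2>Q^{-1/4}$, whose returns $\eta$ preserve $\m$.

\smallskip\noindent\emph{Step 2: the algebra of returns.}
Let $\mathcal B$ be the $K$-subalgebra of $\End\g$ generated by the
$\Ad(\eta)$, for all $\eta\in G(K)$ which preserve $\m$ and satisfy
$\|\eta\|\leq Q^A$. It is spanned by products of at most $d^2$
generators, so $H_1(\mathcal B)\leq Q^C$. It is stable under conjugation
by these $\eta$.

We claim that $\mathcal B$ is not $G$-stable. Otherwise, the elements
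$h\in G(\overline K)$ with $\Ad(h)\in\mathcal B\otimes\overline K$ form
a closed normal subgroup. It contains the return $\eta$ of a separated
step $s\in\mathcal S$. In every simple adjoint quotient of $G$, some
$\lambda_i$ is nontrivial, so the image of $a(s)$ is not integral. By
\eqref{eq:loop}, the image of $\eta$ is nontrivial. The normal subgroup
therefore contains $G'$. As $\mathcal B$ preserves $\m$, the subspace
$\m$ is $G$-stable. It contains a conjugate of $\ttt$, which contradicts
(A2).

\smallskip\noindent\emph{Step 3: the torus normalizes this algebra.}
Let $w_0$ be a Pl\"ucker vector of $\mathcal B$ and $w=\gamma w_0$. For
$s\in\mathcal S$, we have $\eta w_0\in K^\times w_0$, hence
\[
H_{a(s)x(z)}(w)=H_{x(zs)}(\gamma'w_0)=H_{x_0}(w_0)=H_{x(z)}(w)\,.
\]
This common value is at most $Q^C$. Every nonzero weight component $w'$
of $w$ satisfies $H_{x(z)}(w')=H_{x_0}(\gamma^{-1}w')\geq Q^{-C}$. Since
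$\Prob(\mathcal S)>Q^{-1/4}$, Lemma \ref{lem:growth} shows that $w$ has
a single weight.

Let $M$ be the reduced identity component of the stabilizer of
$\mathcal B$. We have proved that
$T\subset\gamma M\gamma^{-1}\neq G$. With
$\mathfrak l=\Lie(M)\cap\g(K)$, the subalgebra
$\Ad(\gamma)\mathfrak l$ is intermediate. It is $T$-stable because
$T(K)$ is Zariski dense in $T$. By Lemma \ref{lem:constr} (2),
\[
\Delta\leq H_{x(z)}(\Ad(\gamma)\mathfrak l)=H_{x_0}(\mathfrak l)\leq R^C\,.
\qedhere
\]
\end{proof}

\section{Additional invariance at one place}\label{sec:inv}

We begin with a bounded generation lemma.

\begin{lemm}\label{lem:gen}
Let $v$ be a place of sufficiently large norm, with residue field $\F$.
Let $\mathcal L$ be a set of cocharacters of $G$ over $\OO_v$, each
geometrically conjugate to some $\lambda_i$. Assume that their images
generate the cocharacters of $G/G'$ and that their derivatives span
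$\g(\F)$. Then every element of $G(\OO_v)$ is a product of at most $C$
elements $\lambda(\xi)$ with $\lambda\in\mathcal L$ and
$\xi\in\OO_v^\times$.
\end{lemm}

\begin{proof}
Choose $d$ cocharacters whose derivatives form a basis of $\g(\F)$.
Their product is a morphism $\mathbb G_m^d\to G$ of bounded degree,
which is \'etale at the identity modulo $v$. Its \'etale locus has at
least $|\F|^d/2$ points over $\F$, and each fibre contains boundedly
many of them, by B\'ezout's theorem. By Hensel's lemma, the image
$\Sigma$ of $(\OO_v^\times)^d$ has Haar measure at least $c$ in
$G(\OO_v)$, and nonempty interior.

The translates of $\Sigma$ by every third vertex of a geodesic, for the
word metric defined by $\Sigma\cup\Sigma^{-1}$, are disjoint. So the
group generated by $\Sigma$ has bounded diameter. It also has bounded
index, so it contains a normal subgroup of bounded index. The latter
meets each root group $U_\alpha(\OO_v)\simeq\OO_v$ in an additive
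subgroup of index less than $|\F|$, stable under multiplication by the
squares of $\F^\times\subset\OO_v^\times$. Such a subgroup is an
$\F$-subspace, hence is all of $\OO_v$. So $\Sigma$ generates a group
containing $G'(\OO_v)$. The hypothesis on $G/G'$ concludes, only
boundedly many distinct images of cocharacters being involved.
\end{proof}

For a compact open subgroup $U$ of $G(\A)^1$, let $h_U$ be the density,
with respect to $m_X$, of the average of $\mu$ under $U$. We write
$h_\n=h_{\K(\n)}$.

\begin{prop}\label{prop:inv}
There is a constant $A$ with the following property. Assume that $Y$ is
semistable, and let $Q$ be the least scale. Let $k\geq1$ and $\n$
satisfy $\deg\n\leq Q^{1/8}$ and $(\N(\n)Q^k)^A<\Delta$. Then there is a
place $u\in\PP(Q^2,\n)$, lying over a place $v$ of $K$, such that
\[
\|h_{\n+bv}-h_\n\|_1\leq Q^C\,(2/3)^{k/2}\,.
\]
\end{prop}

\begin{proof}
For $u\in\PP(Q^2,\n)$ over $v$, let $f_u$ be the sign of
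$h_{\n+bv}-h_\n$, which has level $\n+bv$. For $\kappa\in G(\OO_v)$, let
$F_u(\kappa)=\int f_u(\kappa y)\,d\mu(y)$. Then
\begin{equation}\label{eq:F}
\|h_{\n+bv}-h_\n\|_1=F_u(1)-\int_{G(\OO_v)}F_u(\kappa)\,d\kappa\,.
\end{equation}
We will find $u$ such that $F_u$ is almost constant.

\smallskip\noindent\emph{Step 1: averaging over a cube.}
Let $s_1,\dots,s_k$ be independent random steps from $\PP(Q,\n)$. For
$I\subset\{1,\dots,k\}$, let $s_I=\prod_{j\in I}s_j$. Define
\[
\Phi_{u,\kappa}(y)=2^{-k}\sum_If_u(\kappa\,a(s_I)\,y)\,.
\]
On $\Omega$, this averaging multiplies the Fourier coefficient at $\psi$
by $\prod_j\frac{1+\psi(s_j)}2$. Since $v$ has norm $Q^2$, Lemma
\ref{lem:gap} (2) applies with $\mathfrak f=\n+bv$. It gives
$\E\big|\frac{1+\psi(s_j)}2\big|^2\leq\frac23$ for the nontrivial
characters which occur. Hence, for $z$ uniform and independent of the
steps,
\[
\E\,|\Phi_{u,\kappa}(x(z))-F_u(\kappa)|^2\leq(2/3)^k\,.
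\]
Only the class of $\kappa$ modulo $bv$ matters, and there are at most
$Q^C$ classes. So there is $\epsilon=Q^C(2/3)^{k/2}$ such that, for each
$u$, with probability at least $1-\frac1{10d}$,
\begin{equation}\label{eq:generic}
|\Phi_{u,\kappa}(x(z))-F_u(\kappa)|\leq\epsilon\quad
\text{for all }\kappa\in G(\OO_v)\,.
\end{equation}

Let $\mathfrak s$ be $b$ times the sum of the $2rk$ places of $K$ under
the steps, with multiplicity. Then $\N(\mathfrak s)\leq Q^{Ck}$, and
every $a(s_I)$ conjugates $\K(\n+\mathfrak s)$ into $\K(\n)$. As
$a(s_I)$ is trivial at $v$, we have
\begin{equation}\label{eq:equiv}
\Phi_{u,\kappa}(\omega y)=\Phi_{u,\kappa\omega_v}(y)\quad
\text{for all }\omega\in\K(\n+\mathfrak s)\,.
\end{equation}

\smallskip\noindent\emph{Step 2: nearby points in general position.}
Call \emph{cell} an orbit of $\K(\n+\mathfrak s)$ in $X$. Given the
steps, choose a cell with probability equal to its $\mu$-measure. Then
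choose $z_1,\dots,z_d\in\Omega$ independently, conditioned on
$x(z_i)G(K)$ lying in this cell. Each $z_i$, taken alone, is uniform and
independent of the steps. Finally choose $u\in\PP(Q^2,\n)$ uniformly and
independently of everything else.

By Proposition \ref{prop:mass} and \eqref{eq:reduc}, with probability at
least $19/20$ the cell has a representative $x_0$ with
$\|x_0\|\leq Q^C$. The number of such cells is at most
$J=(\N(\n)Q^k)^C$. So with probability at least $9/10$, the cell has
such a representative and has measure at least $1/(20J)$. Fix $x_0$ for
each such cell, and make measurable choices
\[
x(z_i)\,\gamma_i=\kappa_i\,x_0\quad\text{with}\quad
\gamma_i\in G(K),\ \kappa_i\in\K(\n+\mathfrak s)\,.
\]

If $A$ is large enough, Proposition \ref{prop:closing} shows that
$\Prob(Z(x_0,\m))\leq1/(200\,dJ)$ for every $\m\neq\g$. Suppose that the
sum of the spaces $\Ad(\gamma_j^{-1})\ttt$ for $j<i$ is proper. Then it
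contains $\Ad(\gamma_i^{-1})\ttt$ with conditional probability at most
$1/(10d)$. Thus these $d$ spaces span $\g$, outside an event of
probability $1/10$.

In that case, extract a basis of $\g(L)$ from the vectors
$\Ad(\gamma_i^{-1})E_j$. Let $\theta\in L^\times$ be its determinant in
an $\F_q$-basis of $\g$. We have $\det\Ad(x_0)=1$ and
\[
\Ad(x_0\gamma_i^{-1})E_j=\Ad(\kappa_i^{-1}g)E_j\,.
\]
Therefore $|\theta|_{u'}\leq|\dd|_{u'}^{-d}$ at all places $u'$, and
$\theta$ has $O(\ell)$ zeros. So $\theta$ is a unit at $u$, outside an
event of probability $1/10$. Finally, all the $z_i$ satisfy
\eqref{eq:generic}, outside an event of probability $1/10$. We fix an
outcome which avoids the four bad events.

\smallskip\noindent\emph{Step 3: invariance.}
For $\omega\in G(\OO_v)$, let
$\nu(\omega)=\max_\kappa|F_u(\kappa\omega)-F_u(\kappa)|$. This function
is subadditive and invariant under inversion. It vanishes on the groups
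$g\lambda_j(\OO_v^\times)g^{-1}$, which preserve $\mu$.

The element $\omega_i=\kappa_i\kappa_1^{-1}$ of $\K(\n+\mathfrak s)$
maps $x(z_1)G(K)$ to $x(z_i)G(K)$. By \eqref{eq:generic} and
\eqref{eq:equiv}, we have $\nu(\omega_{i,v})\leq2\epsilon$. Hence
$\nu\leq4\epsilon$ on the images of $\OO_v^\times$ under the
cocharacters $\omega_{i,v}^{-1}\,g\lambda_jg^{-1}\omega_{i,v}$. Their
derivatives span $\g$ modulo $v$, because $\theta$ is a unit at $u$. By
(A1) and Lemma \ref{lem:gen}, we have $\nu\leq C\epsilon$ on
$G(\OO_v)$. Equation \eqref{eq:F} concludes.
\end{proof}

\section{End of the proof of Theorem \ref{theo:main}}\label{sec:end}

Let $Q$ be the least scale, so that $Q\leq\ell^{\,C}$. We may assume
that $\Delta$ is larger than a large fixed power of $\ell\,\N(\n)$,
since otherwise the estimate is trivial. By \eqref{eq:DeltaD}, we then
have $\deg\n\leq r\ell$. Let $k=\lfloor c\log\Delta/\log Q\rfloor$ with
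$c$ small enough, and let $\epsilon=(2/3)^{k/2}$.

Apply Proposition \ref{prop:inv} to $\n$, which gives $u$ over $v$.
Apply it again to $\n+bv$, which gives $u'$ over $v'\neq v$. With
$\n'=\n+bv+bv'$ and $h=h_\n$, we obtain
\begin{equation}\label{eq:two}
\|h_{\n'}-h\|_1\leq Q^C\epsilon\,.
\end{equation}
For $y\in G(\A)^1$, let $\sigma(y)=\|h\circ y-h\|_1$. This function is
subadditive, is invariant under inversion, and vanishes on $\K(\n)$.

\begin{lemm}\label{lem:local}
For every $y\in G'(K_v)$, we have
$\sigma(y)\leq Q^C\epsilon\,(1+\log\|y\|)$.
\end{lemm}

\begin{proof}
Let $a_i=a(s)$, where $s$ has $i$-th coordinate
$\varpi_u\varpi_{u'}^{-1}$ and all other coordinates $1$. By the
definition of $b$, the groups $U=\K(\n)\cap a_i^{-1}\K(\n)a_i$ and
$U'=a_iUa_i^{-1}$ lie between $\K(\n')$ and $\K(\n)$. Averaging
contracts the $L^1$ norm, so \eqref{eq:two} also holds for $h_U$ and
$h_{U'}$. Since $a_i$ preserves $\mu$, we have $h_{U'}\circ a_i=h_U$.
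Hence $\sigma(a_i)\leq2Q^C\epsilon$.

Fix a simple factor of $G'$, and $i$ such that $\lambda_i$ is nontrivial
in the corresponding adjoint quotient. By the Cartan decomposition,
$a_{i,v}\in G(\OO_v)\lambda(\varpi_u)G(\OO_v)$ for a cocharacter
$\lambda$ of the split maximal torus. Some long root $\alpha$ of this
factor satisfies $\langle\alpha,\lambda\rangle\leq-1$. Conjugating
elements of $G(\OO_v)$ by $a_i$, we get $\sigma\leq Q^C\epsilon$ on
$U_\alpha(\varpi_u^{-1}\OO_v)$. By the Weyl group, the same holds for
all long roots of the factor.

By \eqref{eq:coroot}, we have
$\sigma(\alpha^\vee(\varpi_u))\leq Q^C\epsilon$ for these roots. Their
coroots, over all factors, generate the cocharacter lattice of $G'$. The
Cartan decomposition of $G'(K_v)$ gives the result.
\end{proof}

Define $h_0(\zeta y\,G(K))=h(\zeta\,G(K))$ for $\zeta\in\mathcal Z$ and
$y\in G'(\A)$. This function is constant on the $G'(\A)$-orbits. It is
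bounded by $C\N(\n)^C$, since $\mathcal Z$ is relatively compact.

Let $R\geq2$, and let $x=\zeta y\,G(K)$ satisfy $\sys(x)\geq1/R$. By
\eqref{eq:reduc} and Lemma \ref{lem:approx}, we have
$h(x)=h(y'\zeta\,G(K))$ for some $y'\in G'(K_v)$ with
$\|y'\|\leq(RQ\N(\n))^C$. The function $|h\circ y'-h|$ is constant on
the orbit of $\zeta\,G(K)$ under $\K(\n)\cap y'^{-1}\K(\n)y'$. This
orbit has $m_X$-measure at least $(RQ\N(\n))^{-C}$. By Lemma
\ref{lem:local},
\[
|h(x)-h_0(x)|\leq(RQ\N(\n))^C\epsilon\,.
\]
The set $X^{<1/R}$ is $\K$-invariant, so the integral of $h$ over it is
$\mu(X^{<1/R})$. By Proposition \ref{prop:mass} and \eqref{eq:reduc},
\[
\|h-h_0\|_1\leq(Q\N(\n))^C\,(R^C\epsilon+R^{-c})\,.
\]
Both $f$ and $f^+$ have level $\n$, and $\int h_0\,(f-f^+)\,dm_X=0$.
Taking $R=2\epsilon^{-c}$ with $c$ small enough, we get
\[
|\mu(f)-\mu(f^+)|\leq2\,\|h-h_0\|_1\leq(Q\N(\n))^C\epsilon^{\,c}\,.
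\]
Since $\epsilon\leq2\Delta^{-c/\log\ell}$, this proves Theorem
\ref{theo:main}. \qed

\section{Divergent and periodic orbits of maximal tori}\label{sec:appl}

\subsection{Divergent orbits}

\begin{proof}[Proof of Theorem \ref{theo:div}]
We fix a Euclidean norm on $\mathbb L\otimes\mathbb R$. All slices have
the same discriminant. Replacing $g$ by $g_\kk=g\,\kk(\varpi)$ replaces
$h_B$ by $h_B+\kk$. Let $\xi$ be a nonzero $K$-rational vector of weight
$\chi$. The unipotent radical of $B$ changes $\xi$ only by vectors of
other weights. Hence
\begin{equation}\label{eq:iwasawa}
\log_qH_{g_\kk}(\xi)\geq\langle\chi,h_B+\kk\rangle
\quad\text{for every Borel subgroup }B\supset T\,.
\end{equation}
Equality holds for the Pl\"ucker vector of $\p=\Lie P$, when $P$ is a
maximal parabolic subgroup containing $B$. The weights $\chi_P$ of these
vectors generate the dominant cone of $B$.

\smallskip\noindent\emph{The polytope contains a large ball.}
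Let $\overline B,\overline P$ be opposite to $B,P$. By
\eqref{eq:submod},
\[
\langle\chi_P,h_B-h_{\overline B}\rangle
=\log_q\big(H_g(\p)H_g(\overline\p)\big)
\geq\log_qH_g(\p\cap\overline\p)\geq w(g)\,.
\]
Every direction is dominant for some $B$. So the width of $\Pi_g$ is at
least $c\,w(g)$ in every direction, and $\Pi_g$ contains a ball of
radius $c\,w(g)$. For $1\leq t\leq c\,w(g)$, the $t$-neighbourhood of
$\partial\Pi_g$ lies between the images of $\Pi_g$ under the dilations
of ratios $1\pm Ct/w(g)$ about the centre of this ball. Comparing
volumes, this neighbourhood contains at most
$\frac{Ct}{w(g)}\card(\Pi_g\cap\mathbb L)$ points of $\mathbb L$.

\smallskip\noindent\emph{The exterior slices.}
Suppose that $\kk$ is at distance at least $t$ from $\Pi_g$. Some linear
form $\chi$ of norm $1$ then satisfies
$\langle\chi,h_B+\kk\rangle\leq-t$ for all $B$. Choosing $B$ for which
$\chi$ is dominant, we find $P$ with $H_x(\p)\leq q^{-ct}$ for all
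$x\in g_\kk T(\A)^1$. By \eqref{eq:height}, the slice $Y_\kk$ misses the
support of $f$ if $t$ is large in terms of $f$.

\smallskip\noindent\emph{The interior slices.}
Suppose that the ball of radius $t$ about $\kk$ lies in $\Pi_g$. Then
$\max_B\langle\chi,h_B+\kk\rangle\geq t\,\|\chi\|$ for every linear form
$\chi$. By \eqref{eq:iwasawa}, the slice $Y_\kk$ is semistable, and an
intermediate subalgebra on which $T$ has nontrivial determinant has
height at least $q^{ct}$. The other intermediate subalgebras have height
at least $q^{w(g)}$.

Take $t=A(\log\ell)^2$, with $A$ large in terms of $f$. We have
$t\leq c\,w(g)$ if $C_f$ is large enough. On the interior slices,
Theorem \ref{theo:main} gives $\mu_{Y_\kk}(f)=m_X(f)+O_f(1/\ell)$. By
\eqref{eq:DeltaD}, we have $w(g)\leq r\ell$. Bounding trivially the
slices within distance $t$ of $\partial\Pi_g$, and summing over $\kk$,
we obtain the theorem.
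\end{proof}

\begin{rema}\label{rem:gln}
Let $G=\GL_n$ and $\Lambda=g^{-1}\widehat\OO^{\,n}$. For a proper
nonempty subset $I$ of $\{1,\dots,n\}$, let $i_I$ be the index of
$(\Lambda\cap\A^I)\oplus(\Lambda\cap\A^{I^c})$ in $\Lambda$. Then $w(g)$
is comparable to $\min_I\log_qi_I$. Indeed, the stabilizers
$\p,\overline\p$ of $K^I,K^{I^c}$ satisfy
$H_g(\p)H_g(\overline\p)=i_I^{\,n}$, which gives the upper bound.
Conversely, an intermediate subalgebra $\m$ on which $T$ has determinant
$1$ is block diagonal. The discriminant of its order has norm
$H_g(\m)^2$, and it clears the denominators of the projector on any
block $I$. Hence $i_I\leq H_g(\m)^{2n}$.

In the notation of \cite{DPS}, let $R_v$ be principal and
$\mathbf t=(1/s,\dots,1/s)$. Take $g$ trivial at $v$ and equal to
$\mathfrak u_{-\mathbf t}$ elsewhere. Then $D=|s|^{2(n-1)}$ and
$i_I=|s|$ for all $I$. The image of $\overline\mu_g$ in the space of
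$R_v$-lattices is proportional to the sum of orbital measures in
\cite[Theorem 1.2]{DPS}. On locally constant functions, that theorem
thus holds with error $O\big((\log\log|s|)^2/\log|s|\big)$.
\end{rema}

\begin{rema}\label{rem:two}
Let $q$ be even and $G=\SL_2$, so that \eqref{eq:roots} fails. Let
$\A^{(2)}$ be the ring of squares of ad\`eles. The image of $T(\A)$ in
$\PGL_2(\A)$ lies in $\PGL_2(\A^{(2)})$. If the entries of $g$ are
squares, the whole divergent orbit maps into the closed orbit of this
group, which has measure zero. So these orbits do not equidistribute,
although $\Pi_g$ can be arbitrarily long.
\end{rema}

\subsection{Periodic orbits}

\begin{proof}[Proof of Theorem \ref{theo:per}]
Let $\xi$ be a Pl\"ucker vector of a $T$-stable subspace of $K^n$. Its
weight is a $K$-rational character, so $\xi$ is fixed by the maximal
torus $T\cap G'$ of $G'$. Its orbit under a Borel subgroup containing
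this torus is an orbit of a unipotent group, hence is closed. As the
flag variety is complete, $G'\xi$ is closed. So there is a homogeneous
$G'$-invariant polynomial $P$ over $\F_q$, of degree $e>0$, with
$P(\xi)\neq0$. We may take it to transform by a character of $G$. Then
$1=\prod_v|P(g_v\xi)|_v\leq H_g(\xi)^e$, and $Y$ is semistable.

Assume now that $\ttt$ is the only intermediate subalgebra, so that
$\Delta=H_g(\ttt)$. By \eqref{eq:roots}, a maximal torus is the identity
component of the centralizer of its Lie algebra. Hence the map sending
this Lie algebra to the span of the torus is well defined, and its graph
is constructible over $\F_q$.

By Proposition \ref{prop:mass} and \eqref{eq:reduc}, there are
$t\in T(\A)^1$ and $\gamma\in G(K)$ with
$\|gt\gamma\|\leq\ell^{\,C}$. Apply Lemma \ref{lem:constr} (1) to the
torus $\gamma^{-1}T\gamma$. With \eqref{eq:height}, this gives
$D\leq(\ell\Delta)^C$, so that $\Delta\geq D^c$ when $D$ is large.
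Theorem \ref{theo:main} concludes, the factor $\ell^{\,C}$ being
absorbed by decreasing $c$.
\end{proof}

{\small
\begin{thebibliography}{EMMV}

\bibitem[Art]{Art} J.~Arthur. \emph{The characters of discrete series as
orbital integrals}. Invent. Math. {\bf 32} (1976).

\bibitem[BBK]{BBK} V.~Blomer, F.~Brumley and I.~Khayutin. \emph{The
mixing conjecture under GRH}. arXiv:2212.06280.

\bibitem[BL]{BL} J.~Bourgain and E.~Lindenstrauss. \emph{Entropy of
quantum limits}. Comm. Math. Phys. {\bf 233} (2003).

\bibitem[DPS]{DPS} N.-T.~Dang, F.~Paulin and R.~Sayous.
\emph{Equidistribution of divergent diagonal orbits in positive
characteristic}. arXiv:2503.13995.

\bibitem[DS1]{DS1} O.~David and U.~Shapira. \emph{Equidistribution of
divergent orbits and continued fraction expansion of rationals}.
J. London Math. Soc. {\bf 98} (2018).

\bibitem[DS2]{DS2} O.~David and U.~Shapira. \emph{Equidistribution of
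divergent orbits of the diagonal group in the space of lattices}.
Ergodic Theory Dynam. Systems {\bf 40} (2020).

\bibitem[Duk]{Duk} W.~Duke. \emph{Hyperbolic distribution problems and
half-integral weight Maass forms}. Invent. Math. {\bf 92} (1988).

\bibitem[ELMV]{ELMV} M.~Einsiedler, E.~Lindenstrauss, P.~Michel and
A.~Venkatesh. \emph{Distribution of periodic torus orbits and Duke's
theorem for cubic fields}. Ann. of Math. {\bf 173} (2011).

\bibitem[EMMV]{EMMV} M.~Einsiedler, G.~Margulis, A.~Mohammadi and
A.~Venkatesh. \emph{Effective equidistribution and property $(\tau)$}.
J. Amer. Math. Soc. {\bf 33} (2020).

\bibitem[EMV]{EMV} M.~Einsiedler, G.~Margulis and A.~Venkatesh.
\emph{Effective equidistribution for closed orbits of semisimple groups
on homogeneous spaces}. Invent. Math. {\bf 177} (2009).

\bibitem[EMM]{EMM} A.~Eskin, G.~Margulis and S.~Mozes. \emph{Upper
bounds and asymptotics in a quantitative version of the Oppenheim
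conjecture}. Ann. of Math. {\bf 147} (1998).

\bibitem[EMS]{EMS} A.~Eskin, S.~Mozes and N.~Shah. \emph{Unipotent flows
and counting lattice points on homogeneous varieties}. Ann. of Math.
{\bf 143} (1996).

\bibitem[Har]{Har} G.~Harder. \emph{Minkowskische Reduktionstheorie
\"uber Funktionenk\"orpern}. Invent. Math. {\bf 7} (1969).

\bibitem[Hos]{Hos} B.~Host. \emph{Nombres normaux, entropie,
translations}. Israel J. Math. {\bf 91} (1995).

\bibitem[JMV]{JMV} D.~Jao, S.~D.~Miller and R.~Venkatesan.
\emph{Expander graphs based on GRH with an application to elliptic curve
cryptography}. J. Number Theory {\bf 129} (2009).

\bibitem[Kha]{Kha} I.~Khayutin. \emph{Arithmetic of double torus
quotients and the distribution of periodic torus orbits}. Duke Math. J.
{\bf 168} (2019).

\bibitem[Lin]{Lin} E.~Lindenstrauss. \emph{Adelic dynamics and
arithmetic quantum unique ergodicity}. In Current Developments in
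Mathematics 2004, International Press, 2006.

\bibitem[Mar]{Mar} D.~Marker. \emph{Model theory: an introduction}.
Grad. Texts Math. {\bf 217}, Springer, 2002.

\bibitem[OAI]{OAI} OpenAI. \emph{Equidistribution of prime-degree torus
packets with arbitrary local type}; \emph{Equidistribution of primitive
quartic torus packets for arbitrary orders}; \emph{Equidistribution of
primitive sextic torus packets}. Preprints, 2026,
github.com/openai/math.

\bibitem[Ros]{Ros} M.~Rosen. \emph{Number theory in function fields}.
Grad. Texts Math. {\bf 210}, Springer, 2002.

\bibitem[Rud]{Rud} D.~Rudolph. \emph{$\times2$ and $\times3$ invariant
measures and entropy}. Ergodic Theory Dynam. Systems {\bf 10} (1990).

\bibitem[Sae]{Sae} F.~M.~Saettone. \emph{Duke for Drinfeld}.
arXiv:2606.21163.

\bibitem[Saw]{Saw} W.~Sawin. \emph{Bounds for the stalks of perverse
sheaves in characteristic $p$ and a conjecture of Shende and Tsimerman}.
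Invent. Math. {\bf 224} (2021).

\bibitem[SZ]{SZ} U.~Shapira and C.~Zheng. \emph{Limiting distributions
of translates of divergent diagonal orbits}. Compositio Math. {\bf 155}
(2019).

\bibitem[ST]{ST} V.~Shende and J.~Tsimerman. \emph{Equidistribution on
the space of rank two vector bundles over the projective line}.
arXiv:1307.8237.

\end{thebibliography}
}
\end{document}
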